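\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand\R{\mathbb{R}}
\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\newcommand\Var{\mathbf{Var}}
\newcommand\one{\mathbf{1}}
\newcommand\Inf{\operatorname{Inf}}
\newcommand\NS{\operatorname{NS}}
\newcommand\sgn{\operatorname{sgn}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Junta theorems for polynomial threshold functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a polynomial threshold function of degree $d$ and total influence $I$ is $\epsilon$-close to a function of $(I/\epsilon)^2(d+\log(1/\epsilon))^{O(d)}$ variables. This settles, in a strong form, a conjecture of Diakonikolas and Servedio, and replaces the exponential bound given by Friedgut's theorem. For every fixed $d\ge2$, the estimate is optimal apart from the constant in the exponent of the logarithm.

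We also obtain a version of Bourgain's junta theorem for this class, and an extension to arbitrary functions of several polynomial threshold functions. The main tool is a regularization lemma that reads the variables in an order fixed in advance.
\end{abstract}

\maketitle

\section{Introduction}

Let $x$ be a uniformly random point of $\{\pm1\}^n$ and let $f:\{\pm1\}^n\to\{\pm1\}$. The \emph{influence} $\Inf_i(f)$ is the probability that $f(x)$ changes when $x_i$ is flipped, and the \emph{total influence} is
$$\Inf(f):=\Inf_1(f)+\dots+\Inf_n(f).$$
We say that $f$ is \emph{$\epsilon$-close} to $g$ if $\P(f(x)\ne g(x))\le\epsilon$. A \emph{$K$-junta} is a function that depends on at most $K$ variables.

In 1998, Friedgut \cite{Fri} showed that functions of small total influence are essentially juntas.

\begin{theorem}\label{thm:friedgut}
There is a constant $B$ such that every Boolean function $f$ is $\epsilon$-close to a $2^{B\Inf(f)/\epsilon}$-junta.
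\end{theorem}

The tribes function shows that an exponential bound cannot be avoided in general. One may hope to do better for functions with algebraic structure. Consider
\begin{equation}\label{form}
f(x)=\sgn P(x),\qquad P(x)=\sum_{S\subset[n],\,|S|\le d}\widehat P(S)\,x^S,\qquad x^S:=\prod_{i\in S}x_i .
\end{equation}
Such an $f$ is a \emph{polynomial threshold function} (PTF) of degree $d$, and a \emph{halfspace} when $d=1$. After adding a small constant to $P$, we may and always do assume that $P$ has no zero on the cube.

In 2009, Diakonikolas and Servedio \cite{DS} obtained an exponential improvement for halfspaces.

\begin{theorem}\label{thm:DS}
Every halfspace $f$ is $\epsilon$-close to a halfspace that depends on $\Inf(f)^2\cdot\mathrm{poly}(1/\epsilon)$ variables.
\end{theorem}

In the same paper they proposed an extension to higher degree.

\begin{conjecture}\label{conj}
Every PTF $f$ of degree $d$ is $\epsilon$-close to an $(\Inf(f)/\epsilon)^{O(d)}$-junta.
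\end{conjecture}

As far as we know, no bound polynomial in $\Inf(f)$ has been proved for any $d\ge2$. The regularity lemmas for PTFs \cite{DSTW,HKM} produce decision trees of polynomial depth, but such a tree can involve exponentially many variables.

Our first result proves the conjecture. It shows in addition that the power of $\Inf(f)/\epsilon$ does not grow with the degree. Throughout, $d\ge1$ and $0<\epsilon\le1/2$, and $\log$ is taken to base 2.

\begin{theorem}\label{thm:main}
There is an absolute constant $B$ such that every PTF $f$ of degree $d$ is $\epsilon$-close to a PTF of degree $d$ that depends on at most
$$\Big(\frac{\Inf(f)}{\epsilon}\Big)^2\Big(d+\log\frac1\epsilon\Big)^{Bd}$$
variables.
\end{theorem}

The asymptotic form of the Gotsman--Linial conjecture \cite{GL}, recently established in \cite{OAI}, says that a PTF of degree $d$ in $n$ variables has total influence at most $8d\sqrt n$. Theorem \ref{thm:main} is a converse: for fixed $d$ and $\epsilon$, the total influence is at least a constant times the square root of the number of variables needed to approximate $f$. We do not use \cite{OAI} in the proofs.

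Both factors in Theorem \ref{thm:main} are necessary.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that the following holds for every $d\ge2$. There are arbitrarily small $\epsilon$ and, for each of them, PTFs $f$ of degree $d$ with arbitrarily large total influence, such that every function $\epsilon$-close to $f$ depends on at least
$$c\,\Big(\frac{\Inf(f)}{\epsilon}\Big)^2\Big(\frac{\log(1/\epsilon)}{3d}\Big)^{d-1}$$
variables.
\end{theorem}

We have not determined the exact power of $\log(1/\epsilon)$.

Next, we weaken the assumption on $f$. Let $y$ be obtained from $x$ by flipping each coordinate independently with probability $\delta$. The \emph{noise sensitivity} of $f$ is $\NS_\delta(f):=\P(f(x)\neq f(y))$, and it is at most $\delta\Inf(f)$. Bourgain \cite{Bou} proved that a Boolean function whose noise sensitivity is well below $\sqrt\delta$ is close to a junta of size exponential in $1/\delta$. Diakonikolas, Jaiswal, Servedio, Tan and Wan \cite{DJSTW} made the size polynomial for halfspaces. We obtain a linear bound in every degree.

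\begin{theorem}\label{thm:noise}
There is an absolute constant $B$ such that the following holds. Let $0<\delta\le1/2$ and $\Lambda:=(d+\log(1/\epsilon))^{Bd}$. If $f$ is a PTF of degree $d$ with
$$\NS_\delta(f)\le\frac{\epsilon\sqrt\delta}{\Lambda},$$
then $f$ is $\epsilon$-close to a PTF of degree $d$ that depends on at most $\Lambda/\delta$ variables.
\end{theorem}

The majority function on $n$ variables has noise sensitivity $O(\min\{\sqrt\delta,\delta\sqrt n\})$, so neither power of $\delta$ can be improved.

Our last result concerns arbitrary combinations of PTFs, such as intersections of halfspaces. Only the total influence of the combination enters the bound. The constituents may have much larger influence, and may share variables.

\begin{theorem}\label{thm:several}
There is an absolute constant $B$ such that the following holds. Let $f=h(g_1,\dots,g_r)$, where $g_1,\dots,g_r$ are PTFs of degree $d$ and $h:\{\pm1\}^r\to\{\pm1\}$ is arbitrary. Then $f$ is $\epsilon$-close to a junta on at most
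$$(1+\Inf(f))^2\,(dr/\epsilon)^{Bd}$$
variables.
\end{theorem}

The tribes function with $r$ tribes is a union of $r$ halfspaces and has total influence $O(\log r)$. Hence a polynomial dependence on $r$ is unavoidable.

Our strategy is the one used by Meka, Nguyen and Vu \cite{MNV} for the polynomial Littlewood--Offord problem, which builds on \cite{DSTW,HKM}. One fixes influential variables in rounds, each of which leaves a regular polynomial with probability $2^{-O(d)}$. One then treats the regular case directly, using a parameter that survives the restrictions. In \cite{MNV} this parameter is the rank, and for us it is the noise sensitivity.

The new difficulty is that the variables fixed in one round must not depend on the values seen in the earlier rounds. We handle it by a dimension count (Lemma \ref{lem:weights}). A small random family of restrictions is likely to meet any given event that is not too rare, and yet the corresponding restricted polynomials span a space of low dimension. It follows that one short list contains the influential variables of almost all restrictions.

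Section \ref{sec:app} contains some applications. Regular polynomials are studied in Section \ref{sec:reg}, and the regularization lemma is proved in Section \ref{sec:lemma}. We deduce Theorems \ref{thm:main} and \ref{thm:noise} in Section \ref{sec:main}, and Theorem \ref{thm:several} in Section \ref{sec:several}. The examples for Theorem \ref{thm:lower} are given in Section \ref{sec:lower}. The letters $B,C,c$ and the $O(\cdot)$ notation refer to absolute constants.

\section{Applications}\label{sec:app}

\subsection{The conjecture in unbounded degree}
Conjecture \ref{conj} holds with an absolute constant in the exponent, whatever the relative sizes of $d$, $\epsilon$ and $\Inf(f)$.

\begin{corollary}
There is an absolute constant $B$ such that every PTF $f$ of degree $d$ is $\epsilon$-close to an $(\Inf(f)/\epsilon)^{Bd}$-junta.
\end{corollary}

\begin{proof}
Let $\alpha\le1/2$ be the probability of the less likely value of $f$. If $\alpha\le\epsilon$, then $f$ is $\epsilon$-close to a constant. Otherwise, the edge-isoperimetric inequality $\Inf(f)\ge2\alpha\log(1/\alpha)$ (see \cite{OD}) gives
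$$M:=\Inf(f)/\epsilon\ge\max\{2,\log(1/\epsilon)\}.$$
If $d\le M$, then $d+\log(1/\epsilon)\le M^2$, and Theorem \ref{thm:main} gives a junta of size $M^{O(d)}$. If $d>M$, then Theorem \ref{thm:friedgut} gives a junta of size $2^{O(M)}\le M^{O(d)}$.
\end{proof}

\subsection{Circuits of small depth}
Boppana \cite{Bop} proved that a function computed by an AND/OR circuit of size $s$ and depth $D$ has total influence $O(\log s)^{D-1}$. For $D\ge2$, Theorem \ref{thm:friedgut} then gives only a junta of size polynomial in $s$ or larger. Theorem \ref{thm:main} gives the following.

\begin{corollary}
If a PTF of degree $d$ is computed by an AND/OR circuit of size $s$ and depth $D$, then it is $\epsilon$-close to a PTF of degree $d$ that depends on
$$O(\log s)^{2D-2}\,\epsilon^{-2}\,(d+\log(1/\epsilon))^{O(d)}$$
variables.
\end{corollary}

For example, a PTF of fixed degree with a DNF formula of polynomial size is, for fixed $\epsilon$, close to a function of $O(\log^2n)$ variables.

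\section{Regular polynomials}\label{sec:reg}

We use the standard Fourier notation of \cite{OD}. For a real function $P$ on the cube, $\|P\|$ is its $L^2$ norm and $\Inf_i(P):=\sum_{S\ni i}\widehat P(S)^2$. For Boolean functions this agrees with the earlier definition. If $P$ has degree at most $d$, then $\sum_i\Inf_i(P)\le d\|P\|^2$.

We need two forms of the Bonami--Beckner inequality \cite[Chapter 9]{OD}. First, let $Q$ be a polynomial of degree at most $d$ with coefficients in a Euclidean space. Then for $q\ge1$,
\begin{equation}\label{hyp}
\E|Q|^{2q}\le(2q-1)^{dq}\,(\E|Q|^2)^q .
\end{equation}
The vector case follows from the scalar one by the triangle inequality in $L^q$. Second, if $A$ is a subset of the cube of measure $s$ and $0\le\nu\le1$, then
\begin{equation}\label{sse}
\sum_S\nu^{|S|}\,\widehat{\one_A}(S)^2\le s^{2/(1+\nu)} .
\end{equation}

\begin{definition}
A nonzero polynomial $P$ is \emph{$(\tau,\eta)$-regular} if
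$$\sum_{i:\ \Inf_i(P)>\tau\|P\|^2}\Inf_i(P)\le\eta\|P\|^2 .$$
\end{definition}

The norm here includes the constant term. Thus the definition also covers polynomials dominated by their constant term, which are treated as a separate case in \cite{MNV}.

The next proposition says that the sign of a regular polynomial is either nearly constant or about as noise sensitive as majority. Its starting point, the correlation between $P$ and $\sgn P$, goes back to \cite{GL}. The fact that correlation with majority forces large total influence appears in \cite{OW}.

\begin{proposition}\label{prop:regular}
Let $0<\delta,\eta\le1/2$, and let $f=\sgn P$ be of the form \eqref{form}, with $P$ being $(\delta,\eta)$-regular. Then
$$\Var(f)\le\Big(2\log\frac1\eta\Big)^{Cd}\,\frac{\NS_\delta(f)}{\sqrt\delta}+4\cdot3^d\sqrt\eta .$$
\end{proposition}

\begin{proof}
Assume that $\|P\|=1$. H\"older's inequality and \eqref{hyp} with $q=2$ give $\E|P|\ge3^{-d}$. Since $fP=|P|$, we have
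$$\E(fP)-\E f\,\E P\ge(1-|\E f|)\,\E|P|\ge\tfrac12\,3^{-d}\,\Var(f).$$
Let $P'$ be obtained from $P$ by deleting the constant term and every monomial that contains a variable of influence larger than $\delta$. Then $\|P-\E P-P'\|^2\le\eta$, so
\begin{equation}\label{cov}
\E(fP')\ge\tfrac12\,3^{-d}\,\Var(f)-\sqrt\eta .
\end{equation}
Moreover, $\Inf_i(P')\le\delta$ for all $i$, and $\sum_i\Inf_i(P')\le d$.

We now bound $\E(fP')$ from above. Define
$$F:=\sum_S2^{-|S|}\widehat f(S)x^S,\qquad
G:=\sum_{S\ne\emptyset}\frac{2^{|S|}\,\delta}{1-(1-2\delta)^{|S|}}\,\widehat{P'}(S)x^S .$$
Let $y$ be obtained from $x$ by flipping a random set $Z$, which contains each coordinate independently with probability $\delta$. Put $U:=F(x)-F(y)$ and $V:=G(x)-G(y)$. Expanding in the Fourier basis,
\begin{equation}\label{UV}
\E(UV)=2\sum_S\big(1-(1-2\delta)^{|S|}\big)\widehat F(S)\widehat G(S)=2\delta\,\E(fP').
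\end{equation}

The function $F$ is an average of translates of $f$, and the distribution of $(x,y)$ is invariant under translation. Together with the inequality $1-(1-2\delta)^j\le2\delta j$, this gives
\begin{equation}\label{U}
\E|U|\le2\NS_\delta(f),\qquad \E U^2\le4\delta\max_{j\ge1}j4^{-j}=\delta .
\end{equation}

Next we estimate the moments of $V$. Given $Z$, it is a polynomial in $x$ of degree at most $d$. Since $|\widehat G(S)|\le2^{d-1}|\widehat{P'}(S)|$, we have
$$\E(V^2\mid Z)\le4\sum_{i\in Z}\Inf_i(G)\le4^d\delta Y,\qquad Y:=\frac1\delta\sum_{i\in Z}\Inf_i(P').$$
The variable $Y$ is a sum of independent variables with values in $[0,1]$, and $\E Y\le d$. Hence $\E e^Y\le e^{2d}$, and $\E Y^q\le q^qe^{2d}$ for $q\ge1$. By \eqref{hyp},
$$\E V^{2q}\le(2q)^{dq}\,4^{dq}\,\delta^q\,q^qe^{2d}\le(8q)^{2dq}\delta^q .$$
Take $L:=\lceil\ln(1/\eta)\rceil$, $q:=L+1$ and $t:=e(8q)^{2d}\sqrt\delta$. Then
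$$\E\big(V^2\one_{|V|>t}\big)\le t^{-2L}\,\E V^{2L+2}\le\delta e^{-2L}\le\delta\eta^2 .$$
We split the left side of \eqref{UV} according to whether $|V|\le t$. By \eqref{U} and the Cauchy--Schwarz inequality,
$$2\delta\,\E(fP')\le2t\,\NS_\delta(f)+\delta\eta .$$
Since $q\le3\log(1/\eta)$, comparing this with \eqref{cov} finishes the proof.
\end{proof}

For Theorem \ref{thm:several} we also need anti-concentration. The following is \cite[Proposition 3.1]{MNV}, a consequence of the results of \cite{CW,MOO}. If $P$ is a non-constant polynomial of degree at most $d$ with $\max_i\Inf_i(P)\le\tau\Var(P)$, then for all $\alpha>0$,
\begin{equation}\label{anti}
\P(|P|\le\alpha)\le Cd\Big(\frac{\alpha}{\sqrt{\Var(P)}}\Big)^{1/d}+Cd\,\tau^{1/(4d+1)} .
\end{equation}

\begin{lemma}\label{lem:anti}
Let $0<\kappa\le1/4$ and $\gamma:=(\kappa/d)^{2d}$. If $P$ has degree at most $d$, has norm $1$ and is $(\gamma^5,\gamma^5)$-regular, then $\P(|P|\le\gamma)=O(\kappa)$.
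\end{lemma}

\begin{proof}
Let $P'$ be obtained from $P$ by deleting the monomials that contain a variable of influence larger than $\gamma^5$. Then $\P(|P-P'|>\gamma)\le\gamma^3\le\kappa$, so it is enough to bound $\P(|P'|\le2\gamma)$.

If $\Var(P')\le\kappa$, then $(\E P')^2\ge1-\gamma^5-\kappa\ge1/2$, and Chebyshev's inequality gives the bound $4\kappa$. Otherwise, we apply \eqref{anti} to $P'$ with $\alpha=2\gamma$ and $\tau=\gamma^5/\kappa$. Both terms are then $O(\kappa)$.
\end{proof}

\section{An oblivious regularization lemma}\label{sec:lemma}

For $J\subset[n]$ and $\rho\in\{\pm1\}^J$, we write $P_\rho$ for the polynomial in the remaining variables obtained by fixing those in $J$ according to $\rho$.

Given sets $\emptyset=J_0\subset J_1\subset\dots\subset J_T$, let $P_t$ denote the random polynomial $P_\rho$, where $\rho$ is the restriction of $x$ to $J_t$. A \emph{stopping time} is a function $\theta=\theta(x)\in\{1,\dots,T\}$ such that the event $\theta=t$ is determined by the coordinates in $J_t$. It describes a decision tree that reads the variables in a fixed order and adapts only in deciding when to stop.

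\begin{proposition}\label{prop:oblivious}
Let $P$ be of the form \eqref{form}, let $\tau>0$ and let $0<\eta\le1/2$. There are sets $\emptyset=J_0\subset\dots\subset J_T\subset[n]$ with
$$|J_T|\le\frac1\tau\Big(d+\log\frac1\eta\Big)^{Cd},$$
and a stopping time $\theta$, such that $P_\theta$ is $(\tau,\eta)$-regular with probability at least $1-\eta$.
\end{proposition}

In \cite{DSTW,MNV}, a bound of this type holds for the depth of the tree. Here it holds for the total number of variables that appear in the tree.

We first describe the small families of restrictions. Choose a map $\pi:J\to[k]$ and a vector $\sigma\in\{\pm1\}^J$ uniformly and independently, and put
$$\rho(z):=(\sigma_iz_{\pi(i)})_{i\in J},\qquad \mathcal M_k:=\{\rho(z):z\in\{\pm1\}^k\}.$$
These random subcubes are familiar from local decoding. The second moment computation below is a variant of the one behind the sampling lemma of Amireddy, Behera, Paraashar, Srinivasan and Sudan \cite{ABPSS}. What matters for us is that $k$ need only be polylogarithmic in $1/s$.

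\begin{lemma}\label{lem:hit}
Let $A\subset\{\pm1\}^J$ have measure $s>0$, and let $k\ge\ln^2(1/s)$ be a positive integer. Then $\mathcal M_k$ meets $A$ with probability at least $1/15$.
\end{lemma}

\begin{proof}
Let $X$ be the fraction of $z\in\{\pm1\}^k$ with $\rho(z)\in A$. Then $\E X=s$.

For fixed $z$ and $z'$, the pairs $(\rho(z)_i,\rho(z')_i)$, $i\in J$, are independent. Each consists of two uniform signs with correlation $\nu:=\frac1k\sum_jz_jz_j'$. By \eqref{sse},
$$\P\big(\rho(z)\in A,\ \rho(z')\in A\big)=\sum_S\nu^{|S|}\,\widehat{\one_A}(S)^2\le s^{2/(1+|\nu|)}\le s^2e^{2|\nu|\ln(1/s)} .$$
When $z$ and $z'$ are uniform and independent, $\nu$ is the average of $k$ independent signs. Hence $\E e^{a|\nu|}\le2e^{a^2/2k}$ for all $a\ge0$, and so $\E X^2\le2e^2s^2$. It follows that
$$\P(X>0)\ge\frac{(\E X)^2}{\E X^2}\ge\frac1{15}.\qedhere$$
\end{proof}

The norms $\|P_\rho\|$ may range over arbitrarily many scales, and different variables may be influential at different scales. The next lemma shows that one sequence of weights nevertheless controls the normalized influences of almost all restrictions.

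\begin{lemma}\label{lem:weights}
Let $P$ be of the form \eqref{form} and let $J\subset[n]$. For $i\notin J$ and uniformly random $\rho\in\{\pm1\}^J$, put
$$R_i:=\frac{\Inf_i(P_\rho)}{\|P_\rho\|^2}.$$
Let $L\ge4d$ and $W:=15d(2L^2)^d$. Then there are numbers $\lambda_i\ge0$, $i\notin J$, such that
$$\sum_{i\notin J}\lambda_i\le W\qquad\text{and}\qquad\sum_{i\notin J}\E\big(R_i\one_{R_i>\lambda_i}\big)\le2We^{-L}.$$
\end{lemma}

\begin{proof}
For $0<s<1$, let $\lambda_i(s)$ be the largest $\lambda$ with $\P(R_i\ge\lambda)\ge s$. We claim that
\begin{equation}\label{quantile}
\sum_{i\notin J}\lambda_i(e^{-v})\le15d(2v^2)^d\qquad\text{for all }v\ge L .
\end{equation}

Let $k:=\lceil v^2\rceil$, and let $\mathcal V$ be the linear span of the polynomials $P_\rho$, $\rho\in\mathcal M_k$. The map $z\mapsto P_{\rho(z)}$ is a vector-valued polynomial of degree at most $d$ in $k$ variables. Its values lie in the span of its coefficients, so
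$$D:=\dim\mathcal V\le(k+1)^d\le(2v^2)^d .$$
Let $e_1,\dots,e_D$ be an orthonormal basis of $\mathcal V$, and put $m_i:=\sum_{j=1}^D\Inf_i(e_j)$. Each $e_j$ has degree at most $d$, so $\sum_im_i\le dD$.

By the Cauchy--Schwarz inequality, every unit vector $u\in\mathcal V$ satisfies $\Inf_i(u)\le m_i$. In particular, $R_i(\rho)\le m_i$ for all $\rho\in\mathcal M_k$. By Lemma \ref{lem:hit}, $\mathcal M_k$ meets the set $\{R_i\ge\lambda_i(e^{-v})\}$ with probability at least $1/15$. Therefore $\E m_i\ge\lambda_i(e^{-v})/15$. Summing over $i$ proves \eqref{quantile}.

Now take $\lambda_i:=\lambda_i(e^{-L})$. The first assertion is the case $v=L$ of \eqref{quantile}. The function $\lambda_i(s)$ is non-increasing, and for $s$ uniform in $(0,1)$ it has the same distribution as $R_i$. Thus
$$\sum_{i\notin J}\E\big(R_i\one_{R_i>\lambda_i}\big)\le\int_0^{e^{-L}}\sum_{i\notin J}\lambda_i(s)\,ds\le\int_L^\infty15d(2v^2)^de^{-v}\,dv .$$
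Since $L\ge4d$, we have $v^{2d}\le L^{2d}e^{(v-L)/2}$ for $v\ge L$. The last integral is therefore at most $2We^{-L}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:oblivious}]
Let $L:=\lceil C_0(d+\log(1/\eta))^2\rceil$ for a large constant $C_0$, and let $W$ be as in Lemma \ref{lem:weights}. Set
$$T:=4\cdot9^dL,\qquad\Gamma:=e(3L)^{2d},\qquad\tau_0:=\frac{\tau}{2\Gamma}.$$
Given $J_t$, apply Lemma \ref{lem:weights} with $J=J_t$. Form $J_{t+1}$ by adding to $J_t$ all $i$ with $\lambda_i>\tau_0$. These sets do not depend on $x$, and
$$|J_T|\le TW/\tau_0\le L^{O(d)}/\tau ,$$
as required.

Put $N_t:=\|P_t\|^2$. Call round $t$ \emph{successful} if $N_t\ge N_{t-1}/2$. Let $\theta$ be the first successful round, or $T$ if there is none.

We first check that some round is likely to succeed. Condition on the coordinates in $J_t$. Then $N_{t+1}$ is the squared length of a vector-valued polynomial of degree at most $d$ in the newly fixed variables, and its mean is $N_t$. By \eqref{hyp} with $q=2$ and the Paley--Zygmund inequality, round $t+1$ is successful with conditional probability at least $9^{-d}/4$. Hence the probability that all $T$ rounds fail is at most $e^{-L}$.

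Next, we show that a successful round is very likely to leave a regular polynomial. Fix $t<T$. For $i\notin J_{t+1}$, write
$$R_i:=\frac{\Inf_i(P_t)}{N_t},\qquad R_i':=\frac{\Inf_i(P_{t+1})}{N_t}.$$
Let $\E_t$ denote expectation conditioned on the coordinates in $J_t$. Under this conditioning, $R_i'$ is again the squared length of a vector-valued polynomial of degree at most $d$, and $\E_tR_i'=R_i$.

If $R_i\le\tau_0$, then \eqref{hyp} with $q=L+1$ gives
$$\E_t\big(R_i'\one_{R_i'>\tau/2}\big)\le(\Gamma\tau_0)^{-L}(2L+1)^{d(L+1)}R_i^{L+1}\le e^{-L}R_i .$$
If $R_i>\tau_0$, we bound the same expectation by $R_i$. In this case $R_i>\lambda_i$, because $i\notin J_{t+1}$. Since $\sum_iR_i\le d$, Lemma \ref{lem:weights} shows that
$$H_{t+1}:=\sum_{i\notin J_{t+1}}R_i'\one_{R_i'>\tau/2}\qquad\text{satisfies}\qquad\E H_{t+1}\le de^{-L}+2We^{-L}\le3We^{-L}.$$

Suppose that round $t+1$ is successful. Then $\Inf_i(P_{t+1})/N_{t+1}\le2R_i'$ for all $i\notin J_{t+1}$. So $P_{t+1}$ is $(\tau,\eta)$-regular as soon as $H_{t+1}\le\eta/2$. By Markov's inequality and a union bound over the rounds, the probability that $P_\theta$ is not $(\tau,\eta)$-regular is at most
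$$e^{-L}+6TWe^{-L}/\eta .$$
This is at most $\eta$ when $C_0$ is large, because $\ln(7TW/\eta^2)=O(\sqrt L\ln L)$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:noise}}\label{sec:main}

We shall use the following observation twice. Let $J\subset[n]$ and let $\rho$ be uniform in $\{\pm1\}^J$. If $x$ and $x'$ agree on $J$ and are independent elsewhere, then $\P(f(x)\ne f(x'))=\frac12\E\Var(f_\rho)$. Suppose that
\begin{equation}\label{goal}
\E\Var(f_\rho)\le2\epsilon .
\end{equation}
Then some way of fixing the variables outside $J$ turns $f$ into a $|J|$-junta that is $\epsilon$-close to $f$. If $f$ is a PTF of degree $d$, so is this junta.

\subsection{Noise sensitivity}
We prove Theorem \ref{thm:noise}. Let $f=\sgn P$, and apply Proposition \ref{prop:oblivious} with
$$\tau:=\delta,\qquad\eta:=\Big(\frac{\epsilon}{8\cdot3^d}\Big)^2 .$$
We have $\log(1/\eta)=O(d+\log(1/\epsilon))$, so $|J_T|\le\Lambda/\delta$ if $B$ is large enough. Write $f_t:=\sgn P_t$.

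For any Boolean function $g$, any set $J$ of its variables and uniform $\rho\in\{\pm1\}^J$, we have $\E\Var(g_\rho)\le\Var(g)$ and
$$\E\NS_\delta(g_\rho)=\frac12\sum_S\big(1-(1-2\delta)^{|S\setminus J|}\big)\widehat g(S)^2\le\NS_\delta(g).$$
Applying this in each round, we see that $\Var(f_t)$ and $\NS_\delta(f_t)$ are supermartingales. By optional stopping,
$$\E\Var(f_T)\le\E\Var(f_\theta),\qquad\E\NS_\delta(f_\theta)\le\NS_\delta(f).$$

When $P_\theta$ is $(\delta,\eta)$-regular, we bound $\Var(f_\theta)$ by Proposition \ref{prop:regular}. Otherwise we bound it by 1. This gives
$$\E\Var(f_T)\le\eta+\frac\epsilon2+\Big(2\log\frac1\eta\Big)^{Cd}\,\frac{\NS_\delta(f)}{\sqrt\delta}.$$
By the hypothesis on $\NS_\delta(f)$, the last term is at most $\epsilon$ if $B$ is large enough. Thus \eqref{goal} holds for $J=J_T$, and Theorem \ref{thm:noise} follows.

\subsection{Total influence}
We now prove Theorem \ref{thm:main}. If $\Inf(f)\le\epsilon$, then $\Var(f)\le\epsilon$, and \eqref{goal} holds with $J=\emptyset$. Otherwise, let $\Lambda$ be as in Theorem \ref{thm:noise} and put
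$$\delta:=\Big(\frac{\epsilon}{\Lambda\Inf(f)}\Big)^2\le\frac12 .$$
Then $\NS_\delta(f)\le\delta\Inf(f)=\epsilon\sqrt\delta/\Lambda$. By Theorem \ref{thm:noise}, $f$ is $\epsilon$-close to a PTF of degree $d$ that depends on at most $\Lambda/\delta=\Lambda^3(\Inf(f)/\epsilon)^2$ variables. This proves Theorem \ref{thm:main}, with $3B$ in place of $B$.

\section{Functions of several polynomials}\label{sec:several}

In this section we prove Theorem \ref{thm:several}. The function $f$ need not correlate with any one of the defining polynomials. We compare it instead with a Lipschitz function of all of them, and this is where anti-concentration is used.

Write $g_a=\sgn P^{(a)}$ and $I:=\Inf(f)$. For a small constant $c>0$, set
$$\kappa:=\frac{c\epsilon}r,\qquad\gamma:=\Big(\frac\kappa d\Big)^{2d},\qquad\eta:=\gamma^5,\qquad t:=\frac{\epsilon\gamma}{2r(1+I)},\qquad\tau:=\frac{\eta t^2}{9^dd}.$$
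Apply Proposition \ref{prop:oblivious} to each $P^{(a)}$ with parameters $\tau$ and $\eta$. Let $J$ be the union of the $r$ resulting sets of variables. Then
$$|J|\le\frac r\tau\Big(d+\log\frac1\eta\Big)^{Cd}\le(1+I)^2(dr/\epsilon)^{O(d)} ,$$
so it remains to verify \eqref{goal}.

Define $Q_a(x):=P^{(a)}(x)/\|P^{(a)}_\theta\|$ if the stopped polynomial $P^{(a)}_\theta$ is $(\tau,\eta)$-regular, and $Q_a(x):=0$ otherwise. Here $\theta$ is the stopping time belonging to $P^{(a)}$. Both the case distinction and the denominator depend only on the coordinates in $J$. Since $\tau\le\eta$, Lemma \ref{lem:anti} gives
$$\P(|Q_a|\le\gamma)\le\eta+O(\kappa)=O(\kappa).$$

Let $\partial_i$ be the discrete derivative, that is, half the difference of the values at $x_i=1$ and at $x_i=-1$. Consider a $(\tau,\eta)$-regular polynomial $Q$ of degree at most $d$ and norm 1. Its variables of influence larger than $\tau$ contribute at most $\eta$ to $\sum_i\E(\partial_iQ)^2$. For each other variable, \eqref{hyp} gives $\E(\partial_iQ)^4\le9^d\tau\Inf_i(Q)$. Averaging over the stopped polynomials, we obtain
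\begin{equation}\label{deriv}
\sum_{i\notin J}\E\big((\partial_iQ_a)^2\one_{|\partial_iQ_a|>t}\big)\le\eta+\frac{9^dd\tau}{t^2}=2\eta .
\end{equation}

Extend $h$ multilinearly to $[-1,1]^r$, where it and its partial derivatives are bounded by 1 in absolute value. Let $\phi(u):=\max\{-1,\min\{1,u/\gamma\}\}$ and
$$\Phi:=h\big(\phi(Q_1),\dots,\phi(Q_r)\big).$$
We have $\Phi=f$ whenever all $|Q_a|$ exceed $\gamma$. Hence $\P(\Phi\ne f)\le\epsilon/4$ if $c$ is small enough. Also $|\partial_i\Phi|\le(r/\gamma)\max_a|\partial_iQ_a|$, so \eqref{deriv} implies
\begin{equation}\label{derivPhi}
\sum_{i\notin J}\E\big((\partial_i\Phi)^2\one_{|\partial_i\Phi|>rt/\gamma}\big)\le\frac{2r^3\eta}{\gamma^2}=2(r\gamma)^3\le\frac{\epsilon^2}4 .
\end{equation}

For $i\notin J$, define
$$u_i:=\sum_{S\ni i}\frac{\widehat f(S)}{|S\setminus J|}\,x^{S\setminus\{i\}}=\int_0^1T_\nu\,\partial_if\,d\nu ,$$
where $T_\nu$ is the noise operator with correlation $\nu$ acting on the coordinates outside $J$. Since $T_\nu$ is an averaging operator, $\E|u_i|\le\E|\partial_if|=\Inf_i(f)$. By Parseval's identity, $\sum_{i\notin J}\|u_i\|^2\le1$.

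Let $f^\perp:=\sum_{S\not\subset J}\widehat f(S)x^S$, which is $f$ minus its conditional expectation given the coordinates in $J$. Then $\E(f^\perp\Phi)=\sum_{i\notin J}\E(u_i\,\partial_i\Phi)$. We split each term according to whether $|\partial_i\Phi|\le rt/\gamma$. By \eqref{derivPhi} and the Cauchy--Schwarz inequality,
$$\E(f^\perp\Phi)\le\frac{rt}\gamma\,I+\frac\epsilon2\le\epsilon .$$
Finally, $|f^\perp|\le2$ and $|f-\Phi|\le2$, so
$$\E\Var(f_\rho)=\E(f^\perp f)\le\E(f^\perp\Phi)+4\,\P(\Phi\ne f)\le2\epsilon .$$
This is \eqref{goal}, and the proof is complete.

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

Let $k\ge2d$, let $m\ge k^2$ be odd, and put
$$N:=\binom k{d-1},\qquad\beta:=N2^{-k},\qquad\epsilon:=\frac\beta{250}.$$
We use $k$ selector variables $y_1,\dots,y_k$, which we recode to take values in $\{0,1\}$. For each $(d-1)$-subset $S$ of $[k]$ we use a further block of $m$ signs $x_{S,1},\dots,x_{S,m}$. Let $f:=\sgn P$, where
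$$P:=(Nm+1)\Big(\sum_{j=1}^ky_j-d+1\Big)^2+\sum_{|S|=d-1}\ \prod_{j\in S}y_j\ \sum_{i=1}^mx_{S,i}.$$
This polynomial has degree $d$. If $y$ is the indicator of a $(d-1)$-set $S$, then $f$ is the majority of block $S$. For all other $y$, we have $f=1$.

Each selector has influence at most $2\beta$. Majority on $m$ variables has total influence at most $\sqrt m$, and of that order. Therefore
$$\Inf(f)\le2\beta k+\beta\sqrt m\le3\beta\sqrt m=750\,\epsilon\sqrt m .$$
Moreover, $\epsilon\to0$ as $k\to\infty$, and $\Inf(f)\to\infty$ as $m\to\infty$ with $k$ fixed.

Suppose that $g$ depends on at most $Nm/8$ variables. At least $N/2$ of the blocks contain at most $m/4$ of these variables. In such a block, let $X$ be the sum of the variables on which $g$ depends, and let $Y$ be the sum of the others. By Chebyshev's inequality, $\P(X^2\le m/2)\ge1/2$. Since $\E Y^2\ge3m/4$ and $\E Y^4\le3(\E Y^2)^2$, the Paley--Zygmund inequality gives $\P(Y^2>m/2)\ge1/27$.

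The variable $Y$ is symmetric and independent of both $g$ and $X$. So, conditioned on $y$ selecting this block, $g$ differs from $f$ with probability at least $1/108$. Altogether,
$$\P(f\ne g)\ge\frac N2\cdot2^{-k}\cdot\frac1{108}=\frac\beta{216}>\epsilon .$$

Thus every function that is $\epsilon$-close to $f$ depends on more than
$$\frac{Nm}8\ge\frac{N}{8\cdot750^2}\Big(\frac{\Inf(f)}\epsilon\Big)^2$$
variables. To conclude, note that $N\ge(k/d)^{d-1}$ and $\log(1/\epsilon)\le k+8\le3k$.

\begin{thebibliography}{99}

\bibitem{ABPSS} P.~Amireddy, A.~R.~Behera, M.~Paraashar, S.~Srinivasan and M.~Sudan, \emph{Local correction of linear functions over the Boolean cube}, Proc. STOC 2024.

\bibitem{Bop} R.~B.~Boppana, \emph{The average sensitivity of bounded-depth circuits}, Inform. Process. Lett. 63 (1997).

\bibitem{Bou} J.~Bourgain, \emph{On the distribution of the Fourier spectrum of Boolean functions}, Israel J. Math. 131 (2002).

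\bibitem{CW} A.~Carbery and J.~Wright, \emph{Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$}, Math. Res. Lett. 8 (2001).

\bibitem{DJSTW} I.~Diakonikolas, R.~Jaiswal, R.~A.~Servedio, L.-Y.~Tan and A.~Wan, \emph{Noise stable halfspaces are close to very small juntas}, Chicago J. Theoret. Comput. Sci. (2015).

\bibitem{DS} I.~Diakonikolas and R.~A.~Servedio, \emph{Improved approximation of linear threshold functions}, Comput. Complexity 22 (2013); arXiv:0910.3719.

\bibitem{DSTW} I.~Diakonikolas, R.~A.~Servedio, L.-Y.~Tan and A.~Wan, \emph{A regularity lemma and low-weight approximators for low-degree polynomial threshold functions}, Theory Comput. 10 (2014); arXiv:0909.4727.

\bibitem{Fri} E.~Friedgut, \emph{Boolean functions with low average sensitivity depend on few coordinates}, Combinatorica 18 (1998).

\bibitem{GL} C.~Gotsman and N.~Linial, \emph{Spectral properties of threshold functions}, Combinatorica 14 (1994).

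\bibitem{HKM} P.~Harsha, A.~Klivans and R.~Meka, \emph{Bounding the sensitivity of polynomial threshold functions}, Theory Comput. 10 (2014).

\bibitem{MNV} R.~Meka, O.~Nguyen and V.~Vu, \emph{Anti-concentration for polynomials of independent random variables}, Theory Comput. 12 (2016). We follow the numbering of the 2015 arXiv version.

\bibitem{MOO} E.~Mossel, R.~O'Donnell and K.~Oleszkiewicz, \emph{Noise stability of functions with low influences: invariance and optimality}, Ann. of Math. 171 (2010).

\bibitem{OD} R.~O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{OW} R.~O'Donnell and K.~Wimmer, \emph{Approximation by DNF: examples and counterexamples}, Proc. ICALP 2007.

\bibitem{OAI} OpenAI, \emph{Average sensitivity of polynomial threshold functions}, preprint, September 2026, \url{https://github.com/openai/math}.

\end{thebibliography}

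\end{document}
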